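# ALMOST PERIODIC SOLUTIONS OF LARGE GIBBS MEASURE FOR A NONLINEAR BEAM EQUATION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a hinged beam with a cubic restoring force does not thermalize at low temperature $T$. For fixed non-resonant values of the tension and of the mass, all initial data outside a set of Gibbs measure $T^\kappa$ lie on invariant tori of full dimension. The corresponding solutions are almost periodic, and every normal mode keeps its energy for all times up to a relative error $O(T^\kappa)$. In particular the Gibbs measure is not ergodic. No external parameter is varied, and the actions decay only like $j^{-2}$. The small divisors are controlled by fractional moments of the perturbation, taken with respect to the initial data.

*Key words:* nonlinear beam equation, KAM theory, almost periodic solutions, Gibbs measure, small divisors.

## 1. Introduction and main results

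**1.1)** In finite dimension the KAM theorem describes *most* motions of a nearly integrable system, and so disproves the ergodic hypothesis for it. For partial differential equations the theory has mainly produced exceptional motions. Examples are the periodic solutions of the hinged beam, built with Lindstedt series by Mastropietro and Procesi [18], and the finite dimensional tori of [17], [12]. A full analogue of the classical theorem needs tori on which all modes are excited, and a measure with which to count them. Statistical mechanics prescribes the Gibbs measure, studied for PDE in [13], [19], [7]. It gives the same mean energy to every mode, so the actions decay very slowly.

Even the existence of full dimensional tori with polynomially decaying actions was posed as an open problem by Kuksin [16, Problem 7.1]. For the Schrödinger equation with a Fourier multiplier, which supplies infinitely many external parameters, tori with faster than polynomial decay were found by Bourgain [8] and Cong [10]. Large measure sets of Gevrey tori were obtained in [6]. Tong and Li [20] recently reached polynomial decay for almost every multiplier, and showed that a Diophantine condition alone is not sufficient.

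Without external parameters, infinite dimensional tori were first constructed by Bernier, Grébert and Robert [4], by adding one mode at a time with rapidly decreasing amplitudes. Bernier and Procesi [5] obtained tori of full dimension; see [21], [14] for other equations. The tori in these works are negligible for the Gibbs measure. For Gibbs distributed data, approximate conservation of the actions is known over long but finite times, for the Schrödinger equation [3].

Here we prove a KAM theorem for the Gibbs measure of the beam equation

$$v_{tt}+\partial_x^4v-\sigma v_{xx}+\mu v+v^3=0,\qquad v=v_{xx}=0\ \text{ at }x=0,\pi. \tag{1.1}$$

The constant $\sigma>0$ is an axial tension, such as the one exerted by the cables of a suspension bridge, and $\mu\ge0$. The linear frequencies are $\omega_j=\sqrt{j^4+\sigma j^2+\mu}$, $j\ge1$.

**1.2)** We use the following conditions on the two constants.

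**Definition 1.** *$\mathcal M$ is the set of pairs $(\sigma,\mu)$ such that, for some $0<\gamma\le1$ and $\tau>0$:*

*(a) $\sigma\notin\mathbb Z$, and $|q\sigma-q'|\ge\gamma q^{-\tau}$ for all integers $q\ge1$, $q'$ with $q\sigma\ne q'$;*

*(b) $\mu\neq\sigma^2/4$;*

*(c) if $n_1\pm n_2\pm n_3\pm n_4=0$ for some choice of signs, then every sum $\omega_{n_1}\pm\omega_{n_2}\pm\omega_{n_3}\pm\omega_{n_4}$ whose terms do not cancel in pairs has modulus at least $\gamma$.*

Condition (a) excludes only integers and Liouville numbers. By Appendix A2, given (a), all $\mu$ outside a discrete set are allowed. If moreover $\sigma<1$, every $\mu\in[0,\sigma/2]$ other than $\sigma^2/4$ is allowed. For instance $(\frac12,0)\in\mathcal M$.

Given a temperature $T>0$, write

$$v=\sqrt T\,u,\qquad u=\sum_{j\ge1}\frac{z_j+\bar z_j}{\sqrt{\pi\omega_j}}\sin jx,\qquad I_j=|z_j|^2 .$$

Then (1.1) becomes

$$\dot z_j=i\,\partial_{\bar z_j}H,\qquad H=H_0+TH_4,\qquad H_0=\sum_j\omega_jI_j,\qquad H_4=\frac14\int_0^\pi u^4dx. \tag{1.2}$$

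The phase space is $\ell^2$, which corresponds to $(v,v_t)\in H^1_0\times H^{-1}$. The nonlinearity is locally Lipschitz there. The energy of the $j$-th mode is $E_j=T\omega_jI_j$.

Let $\mathsf g$ be the law of independent complex Gaussians $z_j$ with $\mathbb E|z_j|^2=1/\omega_j$. The *Gibbs measure* $\mathsf G_T$ is the probability proportional to $e^{-TH_4}\mathsf g$. Since $H_4\ge0$ has finite mean, $\mathsf G_T$ and $\mathsf g$ differ by $O(T)$ in total variation.

**Theorem 1.** *Let $(\sigma,\mu)\in\mathcal M$. There are $\kappa,T_0>0$ such that for each $T<T_0$ there is a Borel set $\mathcal K_T\subset\ell^2$, with $\mathsf G_T(\mathcal K_T)\ge1-T^\kappa$, having the following property. For every $z\in\mathcal K_T$ there are rationally independent frequencies $\Omega=(\Omega_j)_{j\ge1}$ and a topological embedding $U:\mathbb T^{\mathbb N}\to\ell^2$, with $U(0)=z$, such that $t\mapsto U(\varphi+\Omega t)$ solves (1.2) for every $\varphi$. Moreover, for all $j$ and $\varphi$,*

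$$|U_j(\varphi)-z_je^{i\varphi_j}|\le T^\kappa|z_j|,\qquad|\Omega_j-\omega_j|\le T^\kappa j^{-2}. \tag{1.3}$$

**Corollary.** *With Gibbs probability at least $1-T^\kappa$, the solution of (1.1) is almost periodic and*

$$|E_j(t)-E_j(0)|\le3T^\kappa E_j(0)\qquad\text{for all }j\ge1,\ t\in\mathbb R.$$

*For small $T$ the Gibbs measure is not ergodic.*

For the last assertion, consider the data with a global solution satisfying $\sup_tE_1(t)\le T$. They form an invariant set, whose measure tends to $1-e^{-1}$ as $T\to0$.

The proof uses that the nonlinearity is cubic. It does not cover $\sigma=0$, where relations such as $3=2+2-1$, $3^2=2^2+2^2+1^2$ and their multiples violate (c).

**1.3)** We truncate (1.2) to the modes $j\le N$ and prove estimates uniform in $N$. We fix

$$\delta=10^{-3},\qquad\theta=\tfrac12-\delta,\qquad\nu=\eta/10,\qquad a=2-\nu,\qquad p=1+\eta,$$

where $\eta\ll\delta^2$ is a sufficiently small absolute constant. The constants $C$, and those implicit in $\lesssim$, depend only on $\sigma,\mu$. We write $\langle x\rangle=1+|x|$ and $|k|=\sum|k_j|$.

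The quantity $Y=\sum_jI_j/\omega_j$ is kept as a separate variable. In a monomial $m$ in $z,\bar z,Y$, the factors $z_j,\bar z_j$ are called *legs of mode $j$*. The modes of the legs are $n_1\ge n_2\ge\dots$, with $n_1=1$ if there are no legs. The *harmonic* $k$ of $m$ is defined by $k_j=\#z_j-\#\bar z_j$, and $D(m)=k\cdot\omega$. We say that $m$

- has *order* $v$ if its degree is $2v+2$, with $Y$ counted twice;
- is *balanced* if $n_1\pm n_2\pm\dots=0$ for some signs, or if it has no legs;
- is *idle* if it has legs and $k_{n_1}=0$, so that its highest mode enters only through the action.

The first step removes the fast oscillations by a convergent series.

**Proposition 1.** *There are real polynomials $K_v=\sum c_m m$, made of balanced monomials of order $v$, with the following properties.*

*(i) $K_1=\frac3{4\pi}Y^2-\frac3{16\pi}\sum_jI_j^2/\omega_j^2$, and for $v\ge2$*

$$\sum_m\Big(|c_m|\,n_1^{1.4+\delta}\prod_in_i^{0.3}\Big)^\theta\le C^v,\qquad\sum_{m\text{ idle},\ n_1=j}|c_m|\le C^vj^{-5+3\nu}. \tag{1.4}$$

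*(ii) If $R\ge1$ and $TR^2$ is small, there is a symplectic embedding $\Psi$ of $\{\max|z_j|<R\}$ with $H\circ\Psi=H_0+\sum_vT^vK_v$. Its image contains $\{\max|z_j|<R/2\}$, and it moves $z_j$ by at most $CTR^3j^{-2}$. Each $z_j\circ\Psi$ is a series in $z,\bar z,Y$ whose coefficients of degree $2v+1$ have absolute sum at most $(CT)^v$.*

The second step constructs approximate tori.

**Proposition 2.** *There is $\kappa>0$ such that, for small $T$ and all large $N$, there is a Borel set $\mathcal K^N\subset\mathbb C^N$ of Gaussian measure at least $1-T^\kappa$ with the following property. To each $z\in\mathcal K^N$ correspond $\Omega\in\mathbb R^N$ and $U:\mathbb T^N\to\mathbb C^N$, satisfying $U(0)=z$ and (1.3), such that, for fixed $T$:*

*(i) for each $j$, the functions $U_j$ are equicontinuous on $\mathbb T^{\mathbb N}$ as $N$ and $z$ vary;*

*(ii) for each finitely supported integer vector $k\ne0$, $|k\cdot\Omega|$ has a positive lower bound independent of $z$ and of $N$ large;*

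*(iii) for each $j$ and $t$, the solution of the truncated equation with datum $z$ satisfies $z_j(t)-U_j(\Omega t)\to0$ as $N\to\infty$, uniformly in $z$.*

The idea is to reveal the actions gradually, on nested cells as in Arnold's scheme [2]. Suppose that the precision on the frequencies is improved by a factor $\lambda$. A resonant term then stays resonant with conditional probability about $\lambda$, and its natural size grows by $\lambda^{-2}$. Since $\theta<1/2$, the sum of the $\theta$-th powers of the sizes contracts in the mean. The exponent $1/2$ is that of Chirikov's overlap criterion [9], and fractional moments are borrowed from localization theory [1].

The main obstacle is that the twist of the beam is very weak. A thermal fluctuation of $I_j$ at fixed $Y$ moves $\Omega_j$ by only $Tj^{-6}$. Until that precision is reached the mode $j$ supplies no randomness, and its resonances must be controlled deterministically. This is the purpose of the weights in (1.4) and in §3.

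**1.4)** *Proof of Theorem 1.* Let $\mathcal K_T$ be the set of $z\in\ell^2$, with all $z_j\ne0$, whose truncation lies in $\mathcal K^N$ for infinitely many $N$. By Fatou's lemma $\mathsf g(\mathcal K_T)\ge1-T^\kappa$. After decreasing $\kappa$, the same bound holds for $\mathsf G_T$.

Fix $z\in\mathcal K_T$. By (i) and (1.3), along a subsequence every $\Omega_j$ converges and every $U_j$ converges uniformly. The limits satisfy (1.3), so $U$ is continuous into $\ell^2$. By (ii), $\Omega$ is rationally independent.

The truncated solutions converge to the solution $z(t)$ of (1.2) on its interval of existence. By (iii), $z(t)=U(\Omega t)$ there, so $z(t)$ is bounded and hence global. The line $\{\Omega t\}$ is dense in $\mathbb T^{\mathbb N}$. Therefore each $U(\varphi+\Omega t)$ is a uniform limit of time translates of $z(t)$, and is a solution.

If $U(\varphi)=U(\varphi+\psi)$, uniqueness of solutions and density give $U(\cdot+\psi)=U$. Then (1.3) gives $|e^{in\psi_j}-1|\le T^\kappa$ for all $n$ and $j$. Hence $\psi=0$, and $U$ is an embedding. ∎

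Proposition 1 is proved in §2, and Proposition 2 in §§3–6.

## 2. The resonant normal form

**2.1)** We use the bracket $\{f,g\}=i\sum_j(\partial_{z_j}f\,\partial_{\bar z_j}g-\partial_{\bar z_j}f\,\partial_{z_j}g)$. Thus $\{m,H_0\}=iD(m)m$ and

$$\{m,Y\}=i\Lambda(k)m,\qquad\Lambda(k)=\sum_jk_j/\omega_j .$$

A term in the bracket of two monomials, called its *parents*, arises in one of two ways. Either one leg of a common mode is deleted from each parent, or a factor $Y$ of one parent is replaced by the number $\pm i\Lambda(k)$ of the other. Orders and harmonics add, and balance is preserved.

The next lemma is proved in Appendix A1.

**Lemma 1.** *One has $H_4=K_1+\frac3{4\pi}Y\sum_j(z_j^2+\bar z_j^2)/\omega_j+F$. Here $F$ is a combination of balanced quartic monomials in $z,\bar z$, none of them idle, with coefficients $O(1/(n_1n_2n_3n_4))$. Moreover:*

*(a) a monomial of $F$ divisible by $I_j$ has its two other modes satisfying $l\pm l'=2j$;*

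*(b) $n_1\lesssim\langle D(m)\rangle+n_3n_4$ for the monomials of $F$;*

*(c) uniformly in $j$ and $D$, at most $n^{o(1)}$ of them have a leg of mode $j$, $n_1\le n$ and $|D(m)-D|\le1$.*

We use Deprit's algorithm [11]. As in [15], we remove only terms far from resonance. A related regularizing normal form appears in [4].

On polynomials of order $v$, let $\Pi$ keep the monomials with $|D(m)|<\gamma v^{1/\nu}$. Starting from $G_1=H_4$, define

$$G_v=\frac1{v-1}\sum_{v'+v''=v}\{G_{v'},\chi_{v''}\},\qquad E_v=G_v+\sum_{v'+v''=v}\{K_{v'},\chi_{v''}\},\qquad K_v=\frac1v\,\Pi E_v. \tag{2.1}$$

Here $\chi_v$ is obtained from $(1-\Pi)E_v$ by dividing each monomial by $iD(m)$. By Definition 1(c), $K_1$ is as stated in Proposition 1. By the choice of $\Pi$, the coefficients satisfy

$$v\,|(\chi_v)_m|\lesssim\langle D(m)\rangle^{-1+\nu}|(E_v)_m| . \tag{2.2}$$

Suppose that $[\,\cdot\,]$ is subadditive and increasing in the moduli of the coefficients, and that

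$$[H_4]\lesssim1,\qquad\big[\tfrac1{v'}\{f,\chi_{v''}\}\big]\lesssim[f]\,[E_{v''}]\quad\text{for }f\text{ of order }v'. \tag{2.3}$$

Then $u_v=[G_v]+[E_v]$ satisfies $u_v\le C\sum_{v'+v''=v}u_{v'}u_{v''}$. Comparison with the Catalan numbers gives $u_v\le C^v$. We verify (2.3) for two choices of $[\,\cdot\,]$.

**2.2)** Put $\beta=0.32$ and $\kappa_0=\theta-2\delta$. For $f=\sum c_m m$ let $x_m=(|c_m|\prod n_i^{0.3})^\theta$. Let $\iota_m=n_4^{-\beta}$ if $m$ has order one and four legs, and $\iota_m=1$ otherwise. For $D\in\mathbb Z$, with all sums restricted to $\lfloor D(m)\rfloor=D$, set

$$A_f(D)=\sum\iota_mn_1^{(1.4+\delta)\theta}x_m,\qquad b_f(0,D)=\sum_{Y|m}x_m,\qquad b_f(j,D)=j^{-0.6\theta}\sum_{m\text{ has a leg }j}x_m,$$

$$B_f(D)=b_f(0,D)+\sup_{j\ge1}j^\beta b_f(j,D)+\Big(\sum_{j\ge1}b_f(j,D)^{1/(1-\theta)}\Big)^{1-\theta}.$$

**Lemma 2.** *The bounds (2.3) hold for*

$$[f]=\sup_D\langle D\rangle^{-\delta}A_f(D)+\sup_{D_0}\sum_D\langle D-D_0\rangle^{-\kappa_0}B_f(D).$$

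*Proof.* We first bound $[F]$. By Lemma 1(b), a term of $A_F(D)$ is

$$\lesssim n_1^{\delta\theta}(n_3n_4)^{-0.7\theta}n_4^{-\beta}\lesssim\langle D\rangle^\delta\,n_1^{-\delta/2}\,n_4^{-1.4\theta-\beta+2\delta}.$$

Since $1.4\theta+\beta-2\delta>1$, Lemma 1(c) with $j=n_4$ gives $A_F(D)\lesssim\langle D\rangle^\delta$.

For $B_F$, localize all modes dyadically, with $n_1\sim n_2\sim n$, $n_3n_4\sim P$ and $j\sim Q\lesssim n$. The block has $O(nP)$ monomials, all with $|D|\lesssim n^2$. By Lemma 1(c), its contribution to $b_F(j,D)$ is $\lesssim n^{4\delta}Q^{-0.3}n^{-0.7}P^{-0.35}$. The number of occupied values of $D$ is $\lesssim\min(nP,n^2)$. The number of occupied pairs $(j,D)$ is $\lesssim\min(nP,Qn^2)$.

Apply Cauchy–Schwarz in $D$, using

$$\sum_{|D|\lesssim n^2}\langle D-D_0\rangle^{-2\kappa_0}\lesssim n^{12\delta},\qquad\min(x,y)^{1/2}\le x^{0.35}y^{0.15}.$$

The block contributes

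$$\lesssim n^{11\delta}Q^{-0.3}n^{-0.7}P^{-0.35}(nP)^{0.35}n^{0.3}\,(Q^{0.32}+Q^{0.15})\lesssim n^{-0.03+11\delta},$$

which is summable over the blocks.

The terms $Yz_j^2$ and $Y\bar z_j^2$ give $A\lesssim j^{\delta\theta}$ and $B\lesssim j^{-1.4\theta}$ at $D=\lfloor\pm2\omega_j\rfloor$. This $B$ is in $\ell^{3/2}$, while $\langle D\rangle^{-\kappa_0}\in\ell^3$. The terms $I_j^2$ have $x_m\lesssim j^{-2.8\theta}$, and $(1.4-\delta)\theta+\beta>1$. Hence $[H_4]\lesssim1$.

Now fix a term $c_m m$ of order $v'$. Bracket it with the part $\lfloor D(\cdot)\rfloor=D$ of a polynomial $g$ of order $v''$. We claim that the weights $x$ of the resulting terms have sum

$$\lesssim(v'v'')^\theta\,\iota_mx_m\,B_g(D). \tag{2.4}$$

Let $m$ have $d_j$ legs of mode $j$. Deleting legs contributes $\lesssim(v'')^\theta x_m\sum_jd_j^\theta b_g(j,D)$. We bound this by Hölder's inequality, or by the supremum in $B_g$ when $m$ is quartic. Using a factor $Y$ of $m$ contributes $\lesssim(v'v'')^\theta x_m\sum_jj^{-1.4\theta}b_g(j,D)$, and in this case $\iota_m=1$. Using a factor $Y$ of $g$ contributes $\lesssim(v''|\Lambda(k)|)^\theta x_mb_g(0,D)$, and $|\Lambda(k)|^\theta\lesssim(v')^\theta\iota_m$. This proves (2.4).

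Every leg, and every factor $Y$, of a term of the bracket comes from one of its parents. We apply (2.4) with that parent as $m$, and then Minkowski's inequality. Up to unit shifts of $D$, this gives

$$B_{\{f,g\}}\lesssim(v'v'')^\theta B_f*B_g,\qquad A_{\{f,g\}}\lesssim(v'v'')^\theta(A_f*B_g+B_f*A_g).$$

For $g=\chi_{v''}$, (2.2) gives

$$(v'')^\theta\sum_D\langle D\rangle^\delta B_g(D)\lesssim[E_{v''}],\qquad(v'')^\theta A_g(D)\lesssim\langle D\rangle^{-\kappa_0}[E_{v''}].$$

The second bound in (2.3) follows. ∎

**2.3)** Let $\varpi_0(m)=1$ if $Y$ divides $m$, and $\varpi_0(m)=0$ otherwise. For $j\ge1$ let $\varpi_j(m)=0$ if $m$ has no leg of mode $j$. If it has one, let

$$\varpi_j(m)=\begin{cases}j^{2-\nu}\big(1+j/\langle D(m)\rangle\big)^{1-\nu}&\text{if }I_j\text{ does not divide }m,\\ j^{5-3\nu}&\text{if }m\text{ is idle, }n_1=j\text{ and }m\ne I_j^2,\\ j^{3-2\nu}&\text{otherwise.}\end{cases}$$

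**Lemma 3.** *The bounds (2.3) hold for $[f]=\sup_{j\ge0}\sum_m\varpi_j(m)|c_m|$.*

*Proof.* Call the sum of the $|c_m|$ over a set of monomials its *mass*. In $F$, the monomials with a leg $j$ have mass $\lesssim j^{-2}\log^2(2j)$. Those divisible by $I_j$ have mass $\lesssim j^{-3}\log(2j)$, by Lemma 1(a).

The factor $1+j/\langle D\rangle$ is bounded unless $\langle D\rangle\ll n_1$. In that case $|c_m|\lesssim n_1^{-3}$ by Lemma 1(b). By Lemma 1(c), such terms with a leg $j$ give $\sum|c_m|\,j/\langle D\rangle\le j^{-2+o(1)}$. The explicit terms in Lemma 1 are immediate, so $[H_4]\lesssim1$.

Normalize $[f]=[E_{v''}]=1$ and put $g=v''\chi_{v''}$. The total mass of $f$ is bounded. By (2.2), so is that of $g$, even with the weight $\langle D\rangle^{1-\nu}$. The monomials with a leg $j$ have mass $\lesssim j^{-2+\nu}$ in $f$ and $\lesssim j^{-3+2\nu}$ in $g$. The bracket of two monomials has mass $O(v'v'')$, so it is enough to bound products of masses. The case $j=0$ is clear. For $j\ge1$ there are three cases, according to the resulting monomial.

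*It is not divisible by $I_j$.* If its leg $j$ comes from $g$, use $\varpi_j\le2j^{3-2\nu}$. If the leg comes from $f$, then $\varpi_j$ grows at most by $C\langle D\rangle^{1-\nu}$, where $D$ belongs to the parent in $g$.

*It is divisible by $I_j$ and has weight $j^{3-2\nu}$.* Either a parent is divisible by $I_j$, which gives mass $\lesssim j^{-3+2\nu}$, or both parents have a leg $j$, which gives mass $\lesssim j^{-5+3\nu}$.

*It is idle with $n_1=j$.* If both parents have a leg $j$, we are done. Otherwise exactly one has such a leg, and that parent has $k_j=0$. It is not $I_j^2$, since the bracket would then vanish. If its highest mode is $j$, it is idle and already has weight $j^{5-3\nu}$. If not, it has a leg of mode $l>j$, which must be deleted, so the other parent also has a leg $l$. The mass is then $\lesssim j^{-3+2\nu}\sup_{l>j}l^{-2+\nu}\le j^{-5+3\nu}$. ∎

**2.4)** *Proof of Proposition 1.* Only $O(v^{1/\nu})$ values of $\lfloor D\rfloor$ occur in $K_v$. Hence Lemmas 2 and 3 give (1.4).

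Put $\chi(s)=\sum s^{v-1}\chi_v$, $G(s)=\sum s^{v-1}G_v$ and $K(s)=H_0+\sum s^vK_v$. By Lemma 3 these series converge for $0\le s\le T$ and $\max|z_j|<2R$. On that set $|\{z_j,\chi(s)\}|\lesssim R^3j^{-2}$.

The recursion (2.1) says that $\partial_sG=\{G,\chi\}$ and $\partial_sK=\{K,\chi\}+G$. Let $\Theta_s$ be the flow of $-\chi(s)$. Then $G(s)\circ\Theta_s=H_4$, and so $K(s)\circ\Theta_s=H_0+sH_4$. We take $\Psi=\Theta_T^{-1}$.

Finally, $f=z_j\circ\Theta_s^{-1}$ solves $\partial_sf=\{f,\chi\}$. The masses of its Taylor coefficients in $s$ therefore satisfy $u_v\lesssim\sum_{v''\ge1}u_{v-v''}C^{v''}$, which gives the last assertion. ∎

## 3. Cells and weighted norms

**3.1)** From now on $I_0=Y$. In all formulas the index $0$ is treated like the mode $1$, except that it carries no legs. For a *scale* $J\ge1$ put

$$\rho=J^{-4-a},\qquad t_j=\max(1,j/J).$$

Let $r_j$ be the largest power of $2$ not exceeding $\min(\rho j^4,j^{-a})$. Thus

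$$\rho/r_j\sim j^{-4}t_j^{4+a}=\min(j,J)^{-4}t_j^a. \tag{3.1}$$

**Definition 2.** *A cell of scale $J$ is a product $\mathcal C=\prod_{j=0}^N[\xi_j,\xi_j+r_j]$, where $\xi_j$ is a nonnegative integer multiple of $r_j$ and $\xi_j=0$ for $j>J$. We write $z\in\mathcal C$ if $(I_0,\dots,I_N)\in\mathcal C$. We set $y_j=I_j-\xi_j$, $R_j=(\xi_j+r_j)^{1/2}$, and*

$$\mathcal D(\mathcal C,\epsilon)=\{z\in\mathbb C^N:\ |y_j|<(1+\epsilon)r_j,\ 0\le j\le N\}.$$

For $J'>J$, a cell of scale $J$ is a finite union of cells of scale $J'$, its *subcells*.

As in [8], functions on a cell are expanded in the monomials $m=z^{[k]}y^\alpha$. Here $z^{[k]}$ contains $z_j^{k_j}$ if $k_j\ge0$ and $\bar z_j^{-k_j}$ if $k_j<0$. Such a monomial has $|k_j|+2\alpha_j$ legs of mode $j\ge1$. On a cell we call it *idle* if $n_1>J$ and $k_{n_1}=0$.

Let $i(m)$ be the minimum of $J$ and of the modes occurring in $m$. Put

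$$\deg m=|k|+|\alpha|,\qquad|m|=\prod_jR_j^{|k_j|}r_j^{\alpha_j},\qquad\zeta(m)=i(m)^{-4}+|\Lambda(k)| .$$

Re-expanding $m$ on a subcell preserves its harmonic and its legs above $J'$. It does not increase $\sum|c_m||m|$, because $\xi_j'-\xi_j+r_j'\le r_j$.

For $x>J$, let $q$ be the number of legs of $m$ with mode larger than $x$, and let $\tilde q=\sum_{j>x}|k_j|$. Define $w(x)$, and $w_*(x)$ when $m$ is idle or has $k=0$, by the following table.

| $q$ | $0$ | $1,2$ | $3$ | $4,\ \tilde q=4$ | $4,\ \tilde q=2$ | $4,\ \tilde q=0$ | $5$ | $\ge6$ |
|---|---|---|---|---|---|---|---|---|
| $w$ | 0 | 4 | 5 | 5.1 or 6.6 | 6 | 6 | 7 | 8.1 |
| $w_*$ | 0 | 6 | 6 | not needed | 6 | 8 | 8 | 8 |

The value $5.1$ is used for $x\le J^{1.98}$, and $6.6$ for $x>J^{1.98}$. Set

$$W(m)=\exp\int_J^\infty w(x)\frac{dx}x,\qquad S(m)=\rho^{-2}\zeta(m)W(m)|m|,$$

and define $W_*$ and $S_*$ in the same way from $w_*$. Note that $W(m)\ge t_{n_1}^4$.

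For $f=\sum c_m m$ and a *width* $s\in[1,2]$, write $\hat c_m=|c_m|e^{s\deg m}$ and

$$\|f\|^\theta=\sum_k\Big(\sum_\alpha\hat c_mS(m)\Big)^\theta,\qquad\|f\|_*^p=\sum_{j>J}\Big(\sum_{m\text{ idle},\ n_1=j}\hat c_mS_*(m)\Big)^p,\qquad\|f\|_\circ=\sum_m\hat c_m|m|\,t_{n_1}^{1/2}.$$

Constant terms are counted only in $\|f\|_\circ$. The first quantity controls the perturbation, the second the twist, and the third the coordinate functions. We write $\mathsf df=\sum(\deg m)c_m m$. Reducing the width by $\Delta$ absorbs $\mathsf d$ at the cost of a factor $1/\Delta$.

**3.2)** The bracket $\{m,m'\}$ is a sum of contributions indexed by $j\ge0$, all of harmonic $k+k'$.

For $j\ge1$ the mode $j$ must occur in both parents, and two legs of mode $j$ are deleted. For this contribution, $\sum|c_{m''}||m''|$ is at most

$$C(|k_j|+\alpha_j)(|k'_j|+\alpha'_j)\,|m||m'|/r_j .$$

For $j=0$ no leg is deleted, and the bound is $(\alpha_0|\Lambda(k')|+\alpha_0'|\Lambda(k)|)\,|m||m'|/r_0$. Both bounds follow by writing $z_l\bar z_l=\xi_l+y_l$ and using $R_j^2\ge r_j$.

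**Lemma 4.** *Let $m''$ occur in the $j$-th contribution. Then $t_j^2W(m'')\le W(m)W(m')$. If $m''$ is idle, then either $t_j^2W_*(m'')\le W(m)W(m')$, or one parent, say $m$, is idle with the same $n_1$ and $t_j^2W_*(m'')\le W_*(m)W(m')$.*

*Proof.* We compare exponents at each $x>J$. If at most one parent has legs above $x$, then $j\le x$, and $m''$ has the same $q,\tilde q$ as that parent. Suppose then that $q\ge q'\ge1$. We claim that $w''$, and $w_*''$ when defined, are at most $w+w'-2\cdot\mathbf 1_{x<j}$.

If $x\ge j$, we have $w+w'\ge8$, and $w+w'\ge9$ when $q+q'\ge6$. This suffices.

If $x<j$, then $q''=q+q'-2$. For $q'\le2$ we have $q''\le q$, so $w''\le w+2$. For $q=q'=3$ we have $w''\le6.6$ and $w+w'=10$. In all other cases $w+w'\ge10.1$. This proves the claim for $w''$.

For $w_*''$ only the value $8$ needs checking, and then $q+q'\ge6$. In this range $w+w'\ge10$, unless $q=\tilde q=4$ and $q'=2$. In that case $q''=4$ and $\tilde q''\ge2$, so $w_*''\ne8$.

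The claim gives the first assertion. It also gives the second when the parents have the same highest mode. Otherwise the parent with the higher mode is idle and has the same $n_1$ as $m''$. Wherever both parents have legs we then use $w_*''+2\le10\le w_*+w'$. ∎

**Lemma 5.** *One has*

$$\|\{f,g\}\|\lesssim\rho\,\|\mathsf df\|\,\|\mathsf dg\|,\qquad\|\{f,g\}\|_\circ\lesssim\rho\,\|\mathsf df\|_\circ\,\|\mathsf dg\|,$$

$$\|\{f,g\}\|_*\lesssim\rho\big(\|\mathsf df\|_*\|\mathsf dg\|+\|\mathsf df\|\,\|\mathsf dg\|_*+\|\mathsf df\|\,\|\mathsf dg\|\big).$$

*If $f$ depends only on $y$, and $g$ has only harmonics with $|k|\le L$, then $\mathsf dg$ may be replaced by $Lg$.*

*Proof.* We have $\zeta(m'')\le\zeta(m)+\zeta(m')$. For $j\ge1$, (3.1) gives $\rho/r_j\lesssim t_j^2\min(\zeta(m),\zeta(m'))$. For $j=0$, a parent $m$ containing $y_0$ has $\zeta(m)\ge1$, so $|\Lambda(k')|\le|k'|\min(\zeta(m),\zeta(m'))$. Hence, by Lemma 4,

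$$\sum|c_{m''}|S(m'')\lesssim\rho\,\deg m\,\deg m'\,S(m)S(m').$$

The same computation applies to $S_*$, with the alternatives of Lemma 4. If $k=0$, then $\deg m'$ can be replaced by $|k'|$. Now sum, using that $\ell^\theta$ is a convolution algebra contained in $\ell^1\subset\ell^p$. For $\|\cdot\|_\circ$ use $t_j^2\,t_{n_1(m')}^{1/2}\le W(m')$. ∎

**3.3)** For a function of the actions, $\partial_j$ denotes $\partial/\partial I_j$, with $I_0,\dots,I_N$ regarded as independent.

**Lemma 6.** *(i) Given $f$, there are $\epsilon_j\ge0$ with $\sum_{j\ge0}t_j^2\epsilon_j\lesssim\rho\|f\|$ such that, on $\mathcal D(\mathcal C,\frac14)$,*

$$|\{I_j,f\}|\le\epsilon_jr_j,\qquad|\{z_j,f\}|\le(\epsilon_j+\epsilon_0)|z_j|+\epsilon_jr_j^{1/2}.$$

*(ii) Let $g$ depend only on $y$, and put $\epsilon=\|g\|+\|g\|_*$. Then, with suprema over $|y_l|\le\frac54r_l$,*

$$\sup|\partial_jg|\lesssim\epsilon\min(\rho,j^{-4}),\qquad\sum_{j\ge1}\sum_{0\le i\le j}\big(j^4\sup|\partial_i\partial_jg|\big)^2\lesssim\epsilon^2 .$$

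*Proof.* On these sets $m$ is bounded by $(5/4)^{\deg m}|m|$. This factor, and any fixed power of $\deg m$, are absorbed by $e^{s\deg m}$.

For $j\ge1$ take $\epsilon_j=Cr_j^{-1}\sum|c_m|(\deg m)(5/4)^{\deg m}|m|$, summed over the monomials containing the mode $j$. Define $\epsilon_0$ likewise, summing over all $m$ with $\alpha_0+|\Lambda(k)|$ in place of $\deg m$. By (3.1), $t_j^2|m|/r_j\lesssim\rho S(m)$ whenever $j$ occurs in $m$. This gives (i), and the bound $\epsilon\rho$ in (ii).

Again by (3.1), if $y_j$ divides $m$, respectively $y_iy_j$ divides $m$ with $i\le j$, then

$$\frac{j^4|m|}{r_j}\lesssim S(m)\frac{t_j^6}{W(m)},\qquad\frac{j^4|m|}{r_ir_j}\lesssim S(m)\frac{t_j^6t_i^2}{W(m)} .$$

The same holds with $S_*,W_*$. If $j=n_1>J$, the table shows that the fractions with $W_*$ are at most $1$. Otherwise either $j\le J$, or there is a further action factor above $j$, and then the fractions with $W$ are at most $1$. Since $p\le2$, (ii) follows. ∎

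**Lemma 7.** *Let $g$ depend only on $y$. Let $g^{(2)}$ be the part of degree at least $2$ of its expansion on a subcell of any scale $J'\ge J$. Then, with primes referring to the subcell,*

$$\|g^{(2)}\|'+\|g^{(2)}\|_*'\lesssim(J')^\eta\big(\|\mathsf d^2g\|+\|\mathsf d^2g\|_*\big).$$

*Proof.* Fix $m$ and two of its factors $y_i,y_j$, with $i\le j$. Consider the terms $c'm'$ of the re-expansion in which these are the lowest and the highest surviving factors. They satisfy $\sum|c'||m'|'/(r_i'r_j')\le|m|/(r_ir_j)$. By (3.1),

$$\rho^{-2}\zeta(m)r_ir_j\gtrsim j^4t_j^{-4-a}t_i^{-a},$$

and for $m'$ on the subcell the two sides are comparable.

On $(J,J')$ we have $w_*(x)\ge6\cdot\mathbf 1_{x<j}+2\cdot\mathbf 1_{x<i}$. Hence $\sum|c'|S_*'(m')\lesssim S_*(m)$, which gives the bound on $\|g^{(2)}\|_*'$.

If $m$ has at least six legs above $J'$, or none above $J$, the same argument gives $\sum|c'|S'(m')\lesssim S(m)$. In the remaining cases $m$ is idle and $S'(m')=\max(1,n_1/J')^{-2}S_*'(m')$, where $n_1=n_1(m)$. Hölder's inequality in $n_1$ then costs $C(J')^{1-1/p}\lesssim(J')^\eta$. ∎

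## 4. Small divisors and fractional moments

**4.1)** Put

$$\rho_0=T^{1/4},\qquad\rho_{n+1}=\rho_n^{1+\delta/100},\qquad s_n=1+\frac1{n+1},$$

and let $J_n$ be the corresponding scales. We use only the levels with $J_n^2\le N$.

**Definition 3.** *A cell $\mathcal C$ of scale $J_n$, with ancestors $\mathcal C_0\supset\dots\supset\mathcal C_n=\mathcal C$, is normalized if the following conditions hold.*

*(a) $\mathcal C_0$ contains a point with $|z_j|^2\le J_0^\nu j^{-a}$ for all $j$.*

*(b) A symplectic embedding $\Psi_{\mathcal C}$ of $\mathcal D(\mathcal C,2^{-n-2})$ is given, with*

$$H\circ\Psi_{\mathcal C}=\mathrm{const}+H_0+T(h+P),\qquad h=K_1+g_0+\dots+g_n .$$

*(c) Each $g_l$ is a real function of the actions, with $\|g_l\|+\|g_l\|_*\le\rho_l^{\delta/2}$ on $\mathcal C_l$ at width $s_l$.*

*(d) $P$ is real, has only harmonics $k\ne0$ with $|k|$ even, and at width $s_n$*

$$\|P\|\le\rho_n^\delta,\qquad\|P\|_*\le\rho_n^{-\delta/4}. \tag{4.1}$$

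Fix a normalized cell. Unprimed symbols refer to it, and primed ones to a subcell $\mathcal C'$ of scale $J'=J_{n+1}$. Primed norms are taken at widths between $s_{n+1}$ and $(s_n+s_{n+1})/2$. Put

$$\lambda=\rho'/\rho=\rho^{\delta/100},\qquad L=\log^2\rho .$$

We write $A\lessapprox B$ for $A\le L^CB$. For small $T$, uniformly in $n$, any fixed power of $L$ is smaller than any fixed power of $1/\rho$. Reductions of the width cost only powers of $L$.

Define

$$\Omega_j=\omega_j+T(\partial_jh+\omega_j^{-1}\partial_0h),\qquad d_k=k\cdot\Omega/T.$$

By Lemma 6(ii), on $\mathcal C$ we have $|\Omega_j-\omega_j|\le T^{1/2}j^{-2}$ and

$$\Omega_j=j^2+\frac\sigma2+\frac M{\omega_j}+O(j^{-4}),\qquad M=\frac\mu2-\frac{\sigma^2}8+T\partial_0h. \tag{4.2}$$

By Definition 1(b), $|M|\sim1$.

By Lemma 7, the part of $h$ of degree at least $2$ on $\mathcal C'$ is

$$h^{(2)}=-\frac3{16\pi}\sum_{j\ge1}\frac{(y_j')^2}{\omega_j^2}+\tilde h,\qquad\|\mathsf d\tilde h\|'+\|\mathsf d\tilde h\|_*'\lessapprox(\rho')^{-\eta/5}. \tag{4.3}$$

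Lemma 6(ii) then gives

$$|\Omega_j-\Omega_j(\xi')|\le T(\rho')^{1-\eta/4}\quad\text{on }\mathcal D(\mathcal C',\tfrac14). \tag{4.4}$$

The same bound holds on $\mathcal C$ itself, without primes.

We call $k$ *resonant for $\mathcal C'$* if $0<|k|\le L$ and $|d_k(\xi')|<(\rho')^{1-\eta}$. Let $j_k$ be the smallest mode in the support of $k$.

**Lemma 8.** *Let $k$ be resonant, with $|k|$ even. Then $|\Lambda(k)|\lessapprox\min(j_k,J')^{-4}$. If $j_k>J$, then either $|k|\ge6$, or $|k|=4$ and $j_k>(J')^{1.98}$.*

*Proof.* The number $Z=\sum k_j(j^2+\sigma/2)$ belongs to $\mathbb Z+\sigma\mathbb Z$. By (4.2),

$$|Z+M\Lambda(k)|\lesssim(\rho')^{1-\eta}+|k|\,j_k^{-4}. \tag{4.5}$$

If $Z\ne0$, then $|Z|\gtrsim L^{-\tau}$ by Definition 1(a). This forces $j_k\lessapprox1$, and the lemma follows. If $Z=0$, then (4.5) gives the bound on $\Lambda(k)$.

Suppose further that $Z=0$, $j_k>J$ and $|k|\le4$. Since $\sigma\notin\mathbb Z$, the vector $k$ must correspond to a relation $j_1^2+j_4^2=j_2^2+j_3^2$, with $j_k=j_1<j_2\le j_3<j_4$. Then

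$$j_1^{-2}+j_4^{-2}-j_2^{-2}-j_3^{-2}=(j_1^{-2}-j_2^{-2})(1-\varrho^2),$$

where

$$\varrho=\frac{j_1j_2}{j_3j_4}\le\frac{j_1+j_2}{j_3+j_4}=\frac{j_4-j_3}{j_2-j_1}\le1-\frac1{j_2-j_1}.$$

If $j_2\le2j_1$, the expression is therefore at least $1/(2j_1^3)$. If $j_2>2j_1$, then $\varrho\le1/2$ and the same bound holds. So $|\Lambda(k)|\gtrsim j_k^{-3}$, and (4.5) gives $j_k^{-3}\lesssim(\rho')^{1-\eta}$. Hence $j_k>(J')^{1.98}$. ∎

**4.2)** Let $\mathbb P_{\mathcal C}$ be the probability proportional to $e^{-H_0}dz$ on $\{z\in\mathcal C\}$. Cells for which this set is null are ignored. We call $z$ *regular* if

$$|z_j|^2\le\tfrac14j^{-a}\ \text{ for }j>J_0,\qquad|z_l|^2\ge J_0^{-\nu}(l\log l)^{-2}\ \text{ for all powers of two }l>J_0.$$

Since $Y$ is confined to a very short interval, we vary one action and compensate with a high mode.

**Lemma 9.** *Let $l\in(J,J^2]$ be a power of two, and let $j\ge1$, $j\neq l$. Let $f$ be a real function of the actions with $|(\partial_j-\frac{\omega_l}{\omega_j}\partial_l)f|\ge b$ on $\mathcal C$. Then*

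$$\mathbb P_{\mathcal C}(z\text{ regular},\ |f|\le\epsilon)\lesssim\frac\epsilon{b\,\ell},\qquad\ell=\min(r_j,\ j^{-2},\ \rho^\eta j^2l^{-4}).$$

*Also $\mathbb P_{\mathcal C}(z\text{ regular},\ |Y-c|\le\epsilon)\lesssim\epsilon/\rho$ for every $c$.*

*Proof.* In the variables $I_1,\dots,I_N$, the measure has density proportional to $e^{-\omega\cdot I}$ on a convex set. Along the lines in the given direction, $Y$ is constant. At a regular point, $I_l$ is at distance at least $\rho^\eta l^{-2}$ from the ends of its interval.

So from a regular point we can move $I_j$ by $c\ell$, in at least one direction, without leaving the cell. Along this segment the density changes by a bounded factor. Hence the conditional density on the line is $\lesssim1/\ell$ at all its regular points. The set $|f|\le\epsilon$ meets the line in length at most $2\epsilon/b$, and Fubini's theorem concludes.

For $Y$, take $l\in(J,2J]$ and move $I_l$ alone, by $c\rho\omega_l\le\rho^\eta l^{-2}$. ∎

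Put

$$X_k=\min(t_{j_k},J'/J),\qquad\pi_k=\lambda X_k^{4+a}\in[\lambda,1].$$

Below, the constant $C$ in $\rho^{-C\eta}$ is absolute.

**Lemma 10.** *For $0<|k|\le L$, one has $\mathbb P_{\mathcal C}(z\text{ regular},\ |d_k|\le(\rho')^{1-2\eta})\le\rho^{-C\eta}\pi_k$.*

*Proof.* We may assume $j_k<J'$. With $g=g_0+\dots+g_n$, for $i\ge1$,

$$\partial_id_k=-\frac{3k_i}{8\pi\omega_i^2}+\sum_lQ_{il}k_l,\qquad Q_{il}=\partial_i\partial_lg+\omega_l^{-1}\partial_i\partial_0g .$$

By Lemma 6(ii), $|\partial_id_k|\lesssim Li^{-4}$, and the matrix $(i^3l\sup|Q_{il}|)$ has Hilbert–Schmidt norm $O(\rho_0^{\delta/2})$.

Apply this matrix to the vector $(|k_l|/l)$, which has norm at least $1/j_k$ and at most $L$ nonzero entries. We find a mode $j$ in the support of $k$ such that $j^3|\partial_jd_k|\gtrsim L^{-1/2}/j_k$ on all of $\mathcal C$. Comparison with the upper bound gives $j_k\le j\lesssim L^{3/2}j_k$.

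Let $x=JX_k=\max(J,j_k)$, and take a power of two $l\in(L^3x,2L^3x]$. Then $\frac{\omega_l}{\omega_j}|\partial_ld_k|\lesssim Lj^{-2}l^{-2}$ is negligible compared with $|\partial_jd_k|$. So Lemma 9 applies with $b\gtrapprox j_k^{-4}$ and $\ell\gtrapprox\rho^\eta j_k^4x^{-6}$. The probability is $\lessapprox(\rho')^{1-2\eta}\rho^{-\eta}x^6$, and $\rho'x^{4+a}=\pi_k$. ∎

**4.3)** Let $P_{\rm res}$ be the part of $P$ whose harmonics are resonant for $\mathcal C'$. We call $\mathcal C'$ *good* if

$$\|P_{\rm res}\|'\le\lambda^{2\delta}\|P\|,\qquad\|P_{\rm res}\|_*'\le\lambda^{-\delta/8}\|P\|_* . \tag{4.6}$$

**Lemma 11.** *The regular points whose subcell is not good have $\mathbb P_{\mathcal C}$-measure at most $\lambda^{\delta/10}$.*

*Proof.* Let $m$ have a resonant harmonic $k$, write $X=X_k$, and re-expand $m=\sum c'm'$. Put $i=i'(m')\le\min(j_k,J')$. By Lemma 8, $\zeta'(m')\lessapprox i^{-4}\le t_i^{-4}\zeta(m)$.

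If $i=\min(j_k,J')$, then $t_i=X$. Otherwise $m'$ contains an action factor of mode $i$, which gains $r_i'/r_i\lesssim\lambda t_i^{4+a}$. In that case we use $\lambda t_i^a\le\lambda X^a\le X^{-4}$. Altogether

$$(\rho')^{-2}\sum|c'|\,\zeta'(m')\,|m'|'\lessapprox(\deg m)\,\lambda^{-2}X^{-4}\,\rho^{-2}\zeta(m)|m| . \tag{4.7}$$

Next we claim that $W'(m')\le X^{-8.07}W(m)$. This is clear if $X=1$, since $W$ decreases with the scale. If $|k|\ge6$, or if $m$ has an action factor above $J'$, then $w=8.1$ on $(J,JX)$.

By Lemma 8, in the remaining case $X=J'/J$ and $q=\tilde q=4$ on $(J^{1.98},(J')^{1.98})$. On that interval the exponent drops from $6.6$ to $5.1$. Moreover $w\ge5.1$ on $(J,J')$. The total gain is $5.1+1.98\cdot1.5=8.07$, as claimed.

If $m$ is idle with $n_1>J'$, then $w_*\ge6$ on $(J,J')$ and $w_*=8$ on $(J,JX)$. Hence $W_*'(m')\le\lambda X^{-2}W_*(m)$.

Combine these bounds with (4.7). When $k$ is resonant, its contribution to $\|P\|$ is multiplied by a factor $\lessapprox\pi_k^{-2}X_k^{-0.07}$. Its contribution to each inner sum of $\|P\|_*$ is multiplied by a factor $\lessapprox\pi_k^{-1}$.

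By (4.4) and Lemma 10, a point is regular and has $k$ resonant for its subcell with probability at most $\rho^{-C\eta}\pi_k$. Also $\pi_k^{1-2\theta}X_k^{-0.07\theta}\le\lambda^{2\delta}$, because $12\delta<0.07\theta$. Using Minkowski's inequality for the second norm, we obtain

$$\mathbb E\big[\mathbf 1_{\rm reg}(\|P_{\rm res}\|')^\theta\big]\le\rho^{-C\eta}\lambda^{2\delta}\|P\|^\theta,\qquad\mathbb E\big[\mathbf 1_{\rm reg}(\|P_{\rm res}\|_*')^p\big]\le\rho^{-C\eta}\lambda^{1-p}\|P\|_*^p .$$

Since $\eta\ll\delta^2$, Markov's inequality concludes the proof. ∎

## 5. The iteration

**5.1)** Proposition 1 provides the level $n=0$.

**Lemma 12.** *For small $T$, every cell of scale $J_0$ satisfying Definition 3(a) is normalized by the map $\Psi$ of Proposition 1. Moreover $\|z_j\circ\Psi\|_\circ\lesssim J_0^\nu$.*

*Proof.* We have $R_j^2\le2J_0^\nu j^{-a}$ and $\xi_0\lesssim J_0^\nu$, so we may take $R=J_0^\nu$. A monomial of order $v$ re-expands into terms with $\zeta\lesssim v$ and

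$$\sum|c'||m'|\le(CJ_0^\nu)^{v+1}\prod_in_i^{-a/2}.$$

The table gives $w-qa/2\le1.4+\delta+0.3q$ for $q\ge2$. The value $q=1$ occurs only for $n_2\le x<n_1$, and $n_1\le(2v+1)n_2$ by balance. Similarly $w_*-qa/2\le4+2\nu$ for $q\ge2$. Since $\prod n_i=\exp\int_1^\infty q\,dx/x$, we get

$$W\prod_in_i^{-a/2}\le C^vn_1^{1.4+\delta}\prod_in_i^{0.3},\qquad W_*\prod_in_i^{-a/2}\le n_1^{4+2\nu}.$$

The sequence $j^{-1+5\nu}$ is in $\ell^p$. So by (1.4) both norms of $\sum_{v\ge2}T^{v-1}K_v$ are $\lesssim T\rho_0^{-2}J_0^{3\nu}\le\rho_0$. Let $g_0$ be the part of this sum with $k=0$, and $P$ the rest.

The bound on $z_j\circ\Psi$ follows from Proposition 1(ii), since $t_{n_1}^{1/2}\prod n_i^{-a/2}\le1$. ∎

**5.2)** On a good subcell we remove the harmonics that are no longer resonant.

**Lemma 13.** *Let $\mathcal C'$ be a good subcell of a normalized cell $\mathcal C$. There is a real $\chi$, with $\rho'\|\chi\|'\le\rho^{0.9\delta}$, whose time-one flow $\phi$ makes $\mathcal C'$ normalized with $\Psi_{\mathcal C'}=\Psi_{\mathcal C}\circ\phi$. Moreover*

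$$\|f\circ\phi-f\|_\circ'\le\rho^{\delta/2}\|f\|_\circ,\qquad|H\circ\Psi_{\mathcal C'}-H\circ\Psi_{\mathcal C}|\le\rho^{\delta/2}\ \text{ on }\mathcal C'. \tag{5.1}$$

*Proof.* Re-expansion does not increase $\zeta$, $W$ or $W_*$. Hence $\|P\|'\le\lambda^{-2}\|P\|$ and $\|P\|_*'\le\lambda^{-2}\|P\|_*$.

Write $P=P_{\rm res}+P_{\rm nr}+P_>$, where $P_>$ contains the harmonics with $|k|>L$. Reducing the width gains a factor $\exp(-cL/(n+1)^2)$ on $P_>$, so both its primed norms are at most $\rho$.

We solve

$$\{H_0/T+h,\chi\}=-P_{\rm nr}. \tag{5.2}$$

On the harmonic $k$, the operator on the left is $-id_k(\xi')+\{h^{(2)},\cdot\}$, and $|d_k(\xi')|\ge(\rho')^{1-\eta}$.

The diagonal term of (4.3) multiplies a monomial by a constant times $\sum_jk_jy_j'/\omega_j^2$. For $k_j\ne0$, the factor $y_j'$ changes neither $\zeta'$, nor $n_1$, nor idleness. It increases $W'$ and $W_*'$ by at most $(t_j')^{4.1}$, while $r_j'/\omega_j^2\lesssim\rho'(t_j')^{-4-a}$. The term $\tilde h$ is covered by the last assertion of Lemma 5.

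Therefore $\{h^{(2)},\cdot\}$ has norm $\lessapprox(\rho')^{1-\eta/5}$, both for $\|\cdot\|'$ and for $\|\cdot\|'+\|\cdot\|_*'$. A Neumann series solves (5.2), with

$$\rho'\|\chi\|'\le\lambda^{-2}\rho^\delta,\qquad\rho'\|\chi\|_*'\le\lambda^{-2}\rho^{-\delta/4}.$$

By Lemma 6(i), for times $|t|\le1$ the flow of $\chi$ maps $\mathcal D(\mathcal C',2^{-n-3})$ into $\mathcal D(\mathcal C',2^{-n-2})\subset\mathcal D(\mathcal C,2^{-n-2})$. With $\mathcal Lf=\{f,\chi\}$, equation (5.2) gives

$$(H_0/T+h+P)\circ\phi=H_0/T+h+P_{\rm res}+P_>+\mathcal R,\qquad\mathcal R=\sum_{i\ge1}\mathcal L^i\Big(\frac P{i!}-\frac{P_{\rm nr}}{(i+1)!}\Big).$$

To bound $\mathcal L^i$, apply Lemma 5 $i$ times, dividing the available width into $i$ equal parts. The resulting factor $i^i$ is compensated by $i!$. So the series converges geometrically, with ratio $\lessapprox\lambda^{-2}\rho^\delta$. Each product produced by Lemma 5 contains at most one starred norm. At width $s_{n+1}$ we get

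$$\|\mathcal R\|'\lessapprox\lambda^{-4}\rho^{2\delta}=\rho^{1.96\delta},\qquad\|\mathcal R\|_*'\lessapprox\lambda^{-4}\rho^{3\delta/4}=\rho^{0.71\delta}.$$

Let $g_{n+1}$ be the nonconstant part of $\mathcal R$ with $k=0$. Let the new perturbation be $P_{\rm res}+P_>$ plus the part of $\mathcal R$ with $k\ne0$. By (4.6), Definition 3 holds at level $n+1$.

The same Lie series, estimated in $\|\cdot\|_\circ$, gives the first bound in (5.1). For the second, the difference equals $T\int_0^1(\{P,\chi\}-P_{\rm nr})\circ\phi^t\,dt$. It is bounded using Lemma 5 and $\|P\|_\circ\le\|P\|$. ∎

## 6. Proof of Proposition 2

**6.1)** We start from the data $z\in\mathbb C^N$ that satisfy

$$T^{1/2}j^{-4}\le|z_j|^2\le\tfrac14J_0^\nu j^{-a}\quad\text{for all }j,$$

and the two regularity conditions with a margin of a factor $4$. The variables $\omega_j|z_j|^2$ are standard exponentials, so the excluded set has Gaussian measure $O(J_0^{-\nu})$.

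The point $z^{(0)}=\Psi^{-1}(z)$ satisfies $|z^{(0)}_j-z_j|\le T^{1/2}|z_j|$. By Lemma 12 it lies in a normalized cell of level $0$.

Suppose that $z^{(n)}$ lies in a normalized cell $\mathcal C$, that $\Psi_{\mathcal C}(z^{(n)})=z$, and that $\frac12\le|z_j^{(n)}|/|z_j|\le2$ for all $j$. Then $z^{(n)}$ is regular. Let $\mathcal C'$ be its subcell. We discard $z$ in the following three cases.

1. The subcell $\mathcal C'$ is not good.

2. For some $k\ne0$ supported in $[1,n]$, with $|k|\le n$, one has $|d_k(z^{(n)})|\le(\rho')^{1-2\eta}$.

3. The subcell is good, but for some $j\ge0$ the action $I_j(z^{(n)})$ is within $\epsilon_jr_j'$ of an end of its interval in $\mathcal C'$. Here the $\epsilon_j$ are given by Lemma 6(i) for the function $\chi$ of Lemma 13, so that $\sum(t_j')^2\epsilon_j\lesssim\rho^{0.9\delta}$.

By Lemma 11, the first case has $\mathbb P_{\mathcal C}$-measure at most $\lambda^{\delta/10}$. By Lemma 10, the second has measure at most $(2n+1)^n\rho^{-C\eta}\lambda\le\lambda^{1/2}$.

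For the third, apply Lemma 9 on $\mathcal C'$ to $I_j$ minus an endpoint, with $l\in(J',4J']$ different from $j$. Since $r_j'/\ell\lesssim\rho^{-C\eta}(t_j')^\nu$, the total measure is at most $\rho^{\delta/2}$.

If $z$ is kept, put $z^{(n+1)}=\phi^{-1}(z^{(n)})$. This point lies in $\mathcal C'$, by Lemma 6(i) and the exclusion of case 3. The same exclusion gives $|z_j^{(n)}|^2\ge\epsilon_jr_j'$. Hence at every point $\tilde z\in\mathcal D(\mathcal C',\frac14)$,

$$|\{z_j,\chi\}(\tilde z)|\le\rho^{\delta/4}(|\tilde z_j|+|z_j|). \tag{6.1}$$

Since $\sum_n\rho_n^{\delta/4}\lesssim\rho_0^{\delta/4}$, the ratios $|z_j^{(n)}|/|z_j|$ stay in $[\frac12,2]$. We continue up to the last level $\bar n$ with $J_{\bar n}^2\le N$, and call $\mathcal K^N$ the set of data never discarded. Each level has finitely many cells, so $\mathcal K^N$ is Borel.

**6.2)** To estimate its measure, let $\mathsf G^N=Z_N^{-1}e^{-H}dz$ be the truncated Gibbs measure. It differs from the Gaussian measure by $O(T)$ in total variation, uniformly in $N$. The maps $\Psi_{\mathcal C}$ preserve volume, so

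$$\mathsf m(\mathcal C):=\mathsf G^N(\Psi_{\mathcal C}(\mathcal C))=Z_N^{-1}\int_{z\in\mathcal C}e^{-H\circ\Psi_{\mathcal C}}dz .$$

At level $0$ these numbers have sum at most $1$. By (5.1), the sum grows by at most a factor $\exp\rho_n^{\delta/2}$ at step $n$. So it is at most $2$ at every level.

The function $T(h+P)$ has bounded oscillation on $\mathcal C$. Therefore a set of $\mathbb P_{\mathcal C}$-measure $\epsilon$ has an image of Gibbs measure $\lesssim\epsilon\,\mathsf m(\mathcal C)$. The data discarded at step $n$ thus have Gibbs measure $\lesssim(\rho_{n+1}/\rho_n)^{\delta/10}$. Summing over $n$, the complement of $\mathcal K^N$ has Gaussian measure at most $T^\kappa$ for some $\kappa>0$.

**6.3)** Let $z\in\mathcal K^N$, with cells $\mathcal C_0\supset\dots\supset\mathcal C_{\bar n}$ and final point $\hat z=z^{(\bar n)}$. Let $\Omega$ be the frequency vector of level $\bar n$ at $\hat z$, and define

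$$U(\varphi)=\Psi_{\mathcal C_{\bar n}}\big((\hat z_je^{i\varphi_j})_j\big).$$

Then $U(0)=z$. The first bound in (1.3) follows by applying (6.1) to each flow in $\Psi_{\mathcal C_{\bar n}}$, and Proposition 1(ii) to $\Psi$. The second was noted before (4.2).

*Proof of (i).* By Lemma 12 and (5.1), the functions $f_n=z_j\circ\Psi_{\mathcal C_n}$ satisfy $\|f_n\|_\circ\lesssim J_0^\nu$. The torus $\{(\hat z_je^{i\varphi_j})_j\}$ lies in every $\mathcal C_n$, and on it $|f_{\bar n}-f_n|\lesssim J_0^\nu\rho_n^{\delta/2}$.

For fixed $n$, the Fourier coefficients of $f_n$ on this torus are summable with the weight $e^{|k|}(\max\operatorname{supp}k/J_n)^{1/2}$, uniformly in $N$ and $z$. So, to any given accuracy, $U_j$ is approximated by trigonometric polynomials with bounded coefficients and a fixed finite set of harmonics. This is equicontinuity.

*Proof of (ii).* Let $n=\max(|k|,\max\operatorname{supp}k)$, and take $N$ so large that $\bar n>n$. By the exclusion of case 2, the frequency vector of level $n$ at $z^{(n)}$ satisfies $|k\cdot\Omega|>T\rho_{n+1}^{1-2\eta}$.

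By (4.4), and Lemma 6(ii) applied to $g_{l+1}$, step $l$ changes each frequency by $O(T\rho_{l+1}^{1-\eta/4})$. Summing over $l\ge n$, the final vector satisfies $|k\cdot\Omega|\ge\frac12T\rho_{n+1}^{1-2\eta}$.

*Proof of (iii).* Let $\rho=\rho_{\bar n}$, and let $\hat z(t)$ be the orbit of $\hat z$ under $H_0+T(h+P)$. Apply Lemma 6(i) to $P$. Each action moves at speed at most $\rho r_j$, so the orbit stays in $\mathcal D(\mathcal C_{\bar n},2^{-\bar n-2})$ for $|t|\le\rho^{-1/4}$.

The same lemma and (4.4) give $|\frac d{dt}\hat z_j-i\Omega_j\hat z_j|\le\rho^{1/2}R_j$ for such times. Hence

$$|\hat z_j(t)-\hat z_je^{i\Omega_jt}|\le\rho^{1/4}R_j,\qquad|y_j(t)-y_j(0)|\le\rho^{1/4}r_j .$$

Inserting these bounds in the series $f_{\bar n}$, we obtain

$$|z_j(t)-U_j(\Omega t)|\lesssim J_0^\nu\rho_{\bar n}^{1/4}\qquad\text{for }|t|\le\rho_{\bar n}^{-1/4}.$$

Since $\rho_{\bar n}\to0$ as $N\to\infty$, Proposition 2 is proved. ∎

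## Appendix A1. Proof of Lemma 1

Let $e_j=\sqrt{2/\pi}\sin jx$ and $q_j=(z_j+\bar z_j)/\sqrt{2\omega_j}$, so that $u=\sum q_je_j$. Then

$$\int_0^\pi e_{n_1}e_{n_2}e_{n_3}e_{n_4}\,dx=\frac1{4\pi}\sum_{s_i=\pm1,\ \sum s_in_i=0}s_1s_2s_3s_4 .$$

The quadruples whose modes coincide in pairs contribute $\frac3{4\pi}\big[(\sum q_j^2)^2-\frac12\sum q_j^4\big]$ to $H_4$. Substituting $\sum q_j^2=Y+\sum(z_j^2+\bar z_j^2)/(2\omega_j)$ gives the decomposition and the size of the coefficients.

The remainder $F$ contains no monomial $I_jI_l$, and no monomial $I_jz_l^2$ or $I_j\bar z_l^2$ with $l\ne j$. Together with balance, this gives (a). If $l\pm l'=2j$ and $l,l'\le j$, then $l=l'=j$. So no monomial of $F$ is idle.

For (b) we may assume $n_1>10n_3$. Balance then gives $d:=n_1-n_2=n_3\pm n_4$. If the two highest legs are both $z$ or both $\bar z$, then $\langle D\rangle\gtrsim n_1^2$. Otherwise $d\ne0$, by the previous paragraph, and

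$$|D|\ge d(n_1+n_2)-2n_3^2-C .$$

If $n_4\ge n_3/2$, this gives $n_1\le|D|+4n_3n_4+C$. If $n_4<n_3/2$, then $2n_3^2\le4dn_3\le dn_2$, and so $n_1\le|D|+C$.

For (c), attach signs to the modes to obtain integers $l_1+\dots+l_4=0$ with $l_1=j$. Let $\epsilon_i=1$ for a leg $z$ and $\epsilon_i=-1$ for a leg $\bar z$. The integer $\sum\epsilon_il_i^2$ can take only $O(1)$ values.

If $\epsilon_2=\epsilon_3=\epsilon_4$, this fixes the value of $x^2-xy+y^2$, where $x=l_2-l_4$ and $y=l_3-l_4$. There are $n^{o(1)}$ solutions, by the divisor bound in the Eisenstein integers.

Otherwise we may assume $\epsilon_2=\epsilon_3=-\epsilon_4$. The identity

$$l_2^2+l_3^2-l_4^2-l_1^2=-2(l_1+l_2)(l_1+l_3) \tag{A1.1}$$

then fixes the product $(l_1+l_2)(l_1+l_3)$. If the product is nonzero, the divisor bound applies. If it vanishes, the monomial is an action times two legs of mode $j$. Such a monomial occurs in $F$ only when all its modes equal $j$. ∎

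## Appendix A2. The set $\mathcal M$

Write $\omega_j=j^2+\sigma/2+\varepsilon_j$. The $\varepsilon_j$ all have the same sign, and $|\varepsilon_j|\le|\mu-\sigma^2/4|/(2j^2)$.

Consider a sum as in Definition 1(c). Apart from the $\varepsilon_j$, and up to an overall sign, it has one of three forms.

- With four equal signs, it is at least $4$.
- With three equal signs, it belongs to $2\mathbb Z+\sigma$.
- With two signs of each kind, it is an even integer. By (A1.1) this integer vanishes only when the terms cancel in pairs.

If $0<\sigma<1$ and $0\le\mu\le\sigma/2$, then $|\varepsilon_j|\le\sigma/4$. Hence (c) holds with $\gamma=\sigma/4$.

Now let $\sigma\notin\mathbb Z$ be arbitrary, and let $\mu$ range in a bounded interval. If a sum has modulus less than $\frac12\operatorname{dist}(\sigma,\mathbb Z)$, its smallest mode is bounded. The argument for Lemma 1(c) then leaves only finitely many such sums. Each of them is analytic in $\mu$. None vanishes identically, because distinct $\omega_j$ have distinct branch points. So (c) fails for only finitely many $\mu$ in the interval.

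## References

[1] M. Aizenman and S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys. **157** (1993), 245–278.

[2] V.I. Arnold, *Proof of a theorem of A.N. Kolmogorov on the invariance of quasi-periodic motions under small perturbations of the Hamiltonian*, Russian Math. Surveys **18** (1963), no. 5, 9–36.

[3] D. Bambusi, A. Maiocchi and L. Turri, *A large probability averaging theorem for the defocusing NLS*, arXiv:1805.10072.

[4] J. Bernier, B. Grébert and T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, arXiv:2412.11845.

[5] J. Bernier and M. Procesi, preprint (2026), as described in [21, §1.3].

[6] L. Biasco, L. Corsi, G. Gentile and M. Procesi, *Asymptotically full measure sets of almost-periodic solutions for the NLS equation*, arXiv:2412.02648.

[7] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. **166** (1994), 1–26.

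[8] J. Bourgain, *On invariant tori of full dimension for 1D periodic NLS*, J. Funct. Anal. **229** (2005), 62–94.

[9] B.V. Chirikov, *A universal instability of many-dimensional oscillator systems*, Phys. Rep. **52** (1979), 263–379.

[10] H. Cong, *The existence of full dimensional KAM tori for nonlinear Schrödinger equation*, Math. Ann. **390** (2024).

[11] A. Deprit, *Canonical transformations depending on a small parameter*, Celestial Mech. **1** (1969), 12–30.

[12] L.H. Eliasson, B. Grébert and S.B. Kuksin, *KAM for the nonlinear beam equation*, Geom. Funct. Anal. **26** (2016), 1588–1715.

[13] L. Friedlander, *An invariant measure for the equation $u_{tt}-u_{xx}+u^3=0$*, Comm. Math. Phys. **98** (1985), 1–16.

[14] G. Huang, *Infinite-dimensional invariant tori for generalized Benjamin–Ono equations on the circle*, arXiv:2612.03140.

[15] H. Koch, *A renormalization group for Hamiltonians, with applications to KAM tori*, Ergodic Theory Dynam. Systems **19** (1999), 475–521.

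[16] S.B. Kuksin, *Fifteen years of KAM for PDE*, Amer. Math. Soc. Transl. Ser. 2 **212** (2004), 237–258.

[17] S.B. Kuksin and J. Pöschel, *Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schrödinger equation*, Ann. of Math. **143** (1996), 149–179.

[18] V. Mastropietro and M. Procesi, *Lindstedt series for periodic solutions of beam equations with quadratic and velocity dependent nonlinearities*, arXiv:math/0505283.

[19] H.P. McKean and K.L. Vaninsky, *Statistical mechanics of nonlinear wave equations*, J. Math. Sci. **94** (1999), 1630–1634.

[20] Z. Tong and Y. Li, *What is the fate of full-dimensional tori with polynomial decay in nonlinear Schrödinger equations?*, arXiv:2610.22072.

[21] Y. Wu and X. Yuan, *Infinite-dimensional invariant tori for the perturbed modified KdV equation*, arXiv:2611.24652.
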